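\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\ric}{\mathrm{Ric}}
\newcommand{\rem}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Se}{\mathcal{S}}
\newcommand{\Hy}{\mathcal{H}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \textit{#2}\par\nopagebreak}

\title{Convergence of the three-dimensional Ricci flow\\ toward a unique limit at infinite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

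\begin{document}
\maketitle

\begin{abstract}
We study the flow $\partial_t g=-2\ric-g$ obtained by rescaling an immortal Ricci flow on a closed orientable three-manifold. Nothing is assumed about diameter, injectivity radius or symmetry. Leaving aside flat, Nil and Sol manifolds, which are understood, we prove that $g(t)$ converges smoothly as $t\to\infty$ on an open set which accounts for everything except the necks. No subsequences or diffeomorphisms are needed. Each component of the limit is a complete hyperbolic three-manifold or two-orbifold of finite volume. We also prove the sharp bound $\limsup|\sec|\le\frac12$, and we show that the diameter grows at most linearly.
\end{abstract}

\section{Introduction}

A solution of Hamilton's Ricci flow
$$\partial_{\bar t}\,\bar g=-2\ric(\bar g)$$
is called immortal if it exists for all $\bar t\ge0$. By the work of Perelman \cite{perelman2} and Bamler \cite{bamler}, the Ricci flow with surgery on a closed orientable three-manifold either becomes extinct, or is immortal after finitely many surgeries. The natural length scale of an immortal flow is $\sqrt{\bar t}$, so we put $g(t)=e^{-t}\bar g(e^t)$. Then
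\begin{equation}\label{flow}
\partial_tg=-2\ric-g .
\end{equation}
This is the $\tau$-flow $\partial_tg=-2\ric+\frac1\tau g$ with $\tau=-1$.

For $\tau>0$, Sesum \cite{sesum} asked whether the limit of such a flow is independent of the sequence of times. She proved that it is, if the curvature and the diameter are bounded and one limit soliton is integrable. Integrability was removed in \cite{sunwang,ache}. The diameter bound has been removed for special limits, such as cylinders \cite{fangli} and asymptotically conical solitons \cite{lyz}.

For (\ref{flow}) in dimension three, the same question asks whether the Ricci flow actually converges to a geometrization of the manifold. Hamilton \cite{hamilton} and Perelman showed that the noncollapsed part becomes hyperbolic, and there uniqueness up to diffeomorphisms comes from Mostow rigidity. Bamler proved that the curvature of $g(t)$ is bounded, and that the rest of the manifold collapses along incompressible circles and tori. Assuming bounded diameter, Lott \cite{lott2010} showed that subsequential limits along circles are hyperbolic orbifolds. He has recently settled the flat, Nil and Sol cases with no such assumption \cite{lott2026}. For warped products, Lott and Sesum \cite{lottsesum} showed that the curvature of the base tends to $-\frac12$ on its thick part. Stability among invariant metrics was studied by Knopf \cite{knopf}.

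Hyperbolic orbifolds have moduli, so these results leave room for the flow to wander among them forever. The limits may also be noncompact. We will show that the flow never wanders.

\begin{theorem}\label{main}
Let $M$ be a closed, connected, orientable three-manifold with no flat, Nil or Sol structure. Let $g(t)$ be the rescaling (\ref{flow}) of any immortal Ricci flow on $M$. There are a nonempty open set $\Omega\subset M$, with finitely many components $\Omega_j$, and a smooth tensor $g_\infty\ge0$ on $\Omega$, such that
$$g(t)\to g_\infty\quad\text{in }C^\infty_{\rm loc}(\Omega)\text{ as }t\to\infty ,$$
and the following holds.
\begin{enumerate}
\item Each component is of one of two kinds. Either $O_j=(\Omega_j,g_\infty)$ is a complete manifold of finite volume and curvature $-\frac14$, and the convergence on $\Omega_j$ is exponential. Or there is a Seifert fibration $\pi_j:\Omega_j\to O_j$ over a complete two-orbifold of finite area and curvature $-\frac12$, and $g_\infty=\pi_j^*g_{O_j}$.
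\item Fix $x_j\in\Omega_j$. As $t\to\infty$, $(M,g(t),x_j)$ converges to $O_j$ in the pointed Gromov--Hausdorff sense.
\item If $t_i\to\infty$ and $d_{t_i}(y_i,x_j)\to\infty$ for every $j$, then a subsequence of $(M,g(t_i),y_i)$ converges to a line or a half-line.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{bounds}
Under the same assumptions,
$$\limsup_{t\to\infty}\ \max_M|\sec_{g(t)}|\le\tfrac12,\qquad \diam(M,g(t))\le C(1+t).$$
\end{theorem}

Theorem \ref{main} answers the convergence part of Question 1.8 in \cite{bamler}. On $\Omega$ it also answers Question 1.10, which asks for pointwise convergence. In the original variables, Theorem \ref{bounds} says that $|\sec|\le(\frac12+o(1))/\bar t$ and that the diameter is $O(\sqrt{\bar t}\log\bar t)$. The constant $\frac12$ is attained by the product of a hyperbolic surface with a circle. The lower curvature bound is the first of the four inequalities proposed in Question 1.9 of \cite{bamler}. We do not address the other three. Nor do we determine the size of $M\setminus\Omega$, or the pointwise behavior of $g(t)$ there.

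\medskip
\noindent{\it Outline of the proof of Theorem \ref{main}}
\medskip

At a large time, the manifold consists of three kinds of regions:
\begin{itemize}
\item hyperbolic regions, which do not collapse,
\item Seifert regions, which collapse along circles,
\item necks, which collapse along tori.
\end{itemize}
We show that the deviation from the model geometry is integrable in time on the first two kinds. No \L ojasiewicz inequality is used.

We begin with a sharp pointwise estimate for the limits of necks. It shows that the necks carry little area. An entropy argument then shows that the circles shrink exponentially. Hence the flow is symmetric up to integrable errors, and the area of the base is almost monotone. This controls the curvature of the base.

What remains is the logarithm $u$ of the length of the circles, which almost solves the heat equation. An energy estimate would make $|\nabla u|^2$ integrable in time, but we need this for $|\nabla u|$, and there is no uniform spectral gap. We obtain it from the almost monotone quantity $\iint|u(x)-u(y)|$.

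Section 2 contains the background and the equations for invariant solutions. Both theorems are proved in Section 3.

\section{Background}

From now on $M$ and $g(t)$ are as in Theorem \ref{main}, and $t$ is large. Positive constants $C,c$ may depend on the flow and may change from line to line. We write $\approx$ for equality up to a bounded factor.

Let $\Box=\partial_t-\Delta$. The conjugate heat equation of (\ref{flow}) is $-\partial_tw-\Delta w+(R+\frac32)w=0$. For a smooth function $\phi$, put
$$\kappa_\phi=\Box\phi+R+2\Delta\phi-|\nabla\phi|^2+\tfrac32 .$$
Integration by parts gives
\begin{equation}\label{transport}
\frac{d}{dt}\int Fe^{-\phi}dV=\int(\Box F-\kappa_\phi F)e^{-\phi}dV
=\int\big(\partial_tF-\langle\nabla\phi,\nabla F\rangle-\kappa_\phi F\big)e^{-\phi}dV .
\end{equation}
If $F$ is only Lipschitz, $\Box F$ is understood as a distribution.

Our starting point is \cite[Corollary 1.2 and Theorem 1.4(a),(e)]{bamler}.

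\begin{theorem}[Bamler]\label{bamler}
The curvature of $g(t)$ is uniformly bounded. For every $\mu>0$ and all large $t$, $M$ is the union of at most $C(\mu)$ blocks, each of diameter at most $C(\mu)$, and of necks attached to them. There is a metric $g'$, which is $\mu$-close to $g(t)$ in $C^{[1/\mu]}$, with the following properties.
\begin{enumerate}
\item Each neck is $T^2\times I$, or is doubly covered by it, and has diameter greater than $1/\mu$. There $g'$ is $T^2$-invariant. The orbits are incompressible, have diameter less than $\mu$, and have second fundamental form bounded by $C(\mu)$.
\item Each block is either $o(1)$-close to a truncated hyperbolic piece of $M$, of curvature $-\frac14$, or is Seifert fibered. In the second case $g'$ is $o(1)$-close to $g(t)$ and is invariant under rotation of the fibers. The fibers are incompressible, have length $o(1)$, and have curvature bounded by $C(\mu)$. The base has curvature bounded by $C(\mu)$ and area at least $1/C(\mu)$.
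\end{enumerate}
Here $o(1)$ refers to $t\to\infty$.
\end{theorem}

By Shi's estimates all derivatives of the curvature are bounded too.

Some finite regular cover of $M$ has the property that all Seifert pieces of its torus decomposition are circle bundles over orientable surfaces; see \cite{afw}. Until the last step of the proof, we replace $M$ by this cover. Then all necks are products, and the Seifert blocks have no exceptional fibers.

Let $\Gamma=\pi_1(M)$ act on the universal cover $\tilde M$, and let $d_\gamma(x,t)=d_t(x,\gamma x)$. Define two functions on $M$ by
$$\ell(x,t)=\min_{\gamma\ne1}d_\gamma(\tilde x,t),\qquad \V(x,t)=\vol_tB_t(x,1).$$
We will use Theorem \ref{bamler} in the following form.

\begin{lemma}\label{types}
The injectivity radius of $\tilde M$ is bounded below. We have $\ell\le C$ and $\V\le C\ell$, and both functions change by a bounded factor on unit space-time neighborhoods. For $\delta>0$ and large $t$, the set $\{\V/\ell\ge\delta\}$ is covered by $C(\delta)$ unit balls. At each of its points either $\ell\ge c(\delta)$ or $\ell\le o(1)$.

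If $t_i\to\infty$, a subsequence of $(\tilde M,g(t_i+t),\tilde x_i,\Gamma)$ converges smoothly and equivariantly to $(N,h(t),o,G)$. Here $h(t)$, $t\in\R$, is a complete solution of (\ref{flow}), and $G$ acts freely. We may arrange that one of the following holds at $(x_i,t_i)$.
\begin{itemize}
\item Type 0: $\ell\ge c$. Then $N/G$ is a hyperbolic piece of $M$.
\item Type 1: $\ell\to0$ and $\V/\ell\ge c$. Then $N/G$ is a complete surface, and $dV/\ell$ converges to its area measure. The elements of $\Gamma$ of small displacement are powers of the fiber.
\item Type 2: $\V/\ell\to0$. Then $N=\R\times\R^2$ and $G=\R^2$. The elements of bounded displacement lie in a group $\mathbb Z^2=\langle\gamma_1,\gamma_2\rangle$. We have $d_{\gamma_1^m\gamma_2^n}\approx|m|\ell+|n|\V/\ell$ whenever either side is at most $1$.
\end{itemize}
\end{lemma}

\begin{proof}
On a neck, $g'=ds^2+q(s)$ with $q(s)$ flat. Away from the ends, the Riccati equation and the curvature bound control the second fundamental form independently of $\mu$. Since the tori are incompressible, $\ell$, $\V$ and $\V/\ell$ are uniformly comparable to the systole, the area and the diameter of $q(s)$. The same is true in hyperbolic cusps.

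Inside a Seifert block, $\ell$ is asymptotic to the length of the fiber, and $dV/\ell$ projects asymptotically to the area of the base. In particular $\V/\ell\ge c(\mu)$ there. The tori and the circles unwrap in $\tilde M$, so $\tilde M$ is noncollapsed. The first paragraph of the lemma follows, using one fixed $\mu$ and then $\mu\ll\delta$.

The limit exists by Hamilton's compactness theorem. Type 0 is the hyperbolic case. In type 1, for every $r$ there is $\mu$ such that $B(x_i,r)$ eventually lies in a Seifert block. In type 2, for all $r$ and $\mu$ this ball eventually lies in a neck, and we take for $\gamma_1,\gamma_2$ a reduced basis of the flat torus. In both cases short loops act by translations along the lifted fibers of $g'$. This gives the description of $G$.
\end{proof}

We next record the equations for solutions of (\ref{flow}) with symmetry. They follow from the usual formulas for Riemannian submersions; compare \cite{list,lott2010,lottsesum}.

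\medskip
\noindent{\it Two Killing fields.}
Let $X_1,X_2$ be commuting, pointwise independent Killing fields which do not depend on time. Locally the metric is $ds^2+q(s,t)$. Put
$$\nu=\partial_s,\quad A=\nabla\nu,\quad A'=\nabla_\nu A,\quad H=\tr A,\quad a=|A|^2,\quad b=\log|X_1\wedge X_2| .$$
The eigenvalues of the curvature operator, normalized as sectional curvatures, are $-\det A$ and the two eigenvalues of $-(A'+A^2)$. Let $D$ be the space-time vector field $\partial_t-\nabla b$. The flow equation reads
\begin{equation}\label{torusflow}
\tfrac12q^{-1}Dq=A'-\tfrac12,\qquad [D,\partial_s]=(\tfrac12-a)\partial_s .
\end{equation}

Regard $e^tq$ as a moving curve in the space $GL_2(\R)/O(2)$ of inner products, and identify a tangent vector $\dot q$ with $\frac12q^{-1}\dot q$. This space has nonpositive curvature $\mathcal R$. The curve has tangent $A$ and acceleration $A'$, and it moves with velocity $A'$. The operator $\mathcal L=\nabla_D-\nabla_s^2$ equals $\Box$ on invariant functions. Commuting derivatives, we get
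\begin{equation}\label{AA}
\mathcal LA=(\tfrac12-a)A,\qquad
\mathcal LA'=(1-2a)A'-2\langle A,A'\rangle A+\mathcal R(A',A)A .
\end{equation}
In particular,
\begin{gather}
\nabla b=H\nu,\quad \Box b=-1,\quad Db=\tr A'-1,\quad a=-(R+2\Delta b-|\nabla b|^2),\quad\kappa_b=\tfrac12-a,\label{T1}\\
\Box H=(\tfrac12-a)H,\qquad \Box a=a-2a^2-2|A'|^2 .\label{T2}
\end{gather}
Let $X\neq0$ be a constant combination of $X_1,X_2$, and let $e_1=X/|X|,e_2$ be an orthonormal frame of the orbits. The function $v=b-\log|X|$ satisfies
\begin{equation}\label{T3}
Dv=A'(e_2,e_2)-\tfrac12,\qquad v_{ss}=A'(e_2,e_2)-2A(e_1,e_2)^2 .
\end{equation}

\noindent{\it One Killing field.}
Let $X$ be a Killing field with no zeros, independent of time. Put
$$u=\log|X|,\quad \xi=X/|X|,\quad\Theta=\xi\otimes\xi,\quad f=\langle\xi,\operatorname{curl}\xi\rangle,\quad\sigma=R+2\Delta u-|\nabla u|^2+1 .$$
Then $\partial_t\xi=-(\partial_tu)\xi$, and
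\begin{equation}\label{S1}
\Box u=-\tfrac12-\tfrac12f^2,\qquad\langle\ric,\Theta\rangle-\dv\dv\Theta=\tfrac12f^2,\qquad|g-\Theta|^2=2 .
\end{equation}
The connection orthogonal to $X$ has curvature $\varphi\,dA$, where $\varphi=fe^{-u}$ and $dA$ is the area form of the base. After we pull back by the flow of $-\nabla u$, the connection form evolves by $*(d\varphi+2\varphi\,du)$. Taking the exterior derivative gives the conservation law
\begin{equation}\label{S2}
\Box\varphi-\kappa_u\varphi=2e^{u}\dv(e^{-u}\varphi\nabla u).
\end{equation}
Write $\equiv$ for equality up to terms which have $f$, or a spatial derivative of $f$, as a factor. The formulas for warped products give
\begin{gather}
\kappa_u\equiv\sigma,\qquad\Box\sigma\equiv\sigma^2-\sigma+|\nabla u|^4+2(\Delta u-|\nabla u|^2)^2,\qquad\nabla_Y\xi\equiv-\langle Y,\xi\rangle\nabla u,\label{S3}\\
\ric+\tfrac12(g-\Theta)\equiv\tfrac12(\sigma+|\nabla u|^2)(g-\Theta)-\nabla^2u-du\otimes du-(\Delta u-|\nabla u|^2)\Theta .\label{S4}
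\end{gather}
All operators in these formulas are those of the three-dimensional metric.

\section{Uniqueness of the limit}

\subsection{The construction of two weights}

We first define $b$ and $u$ on all of $M$. The existence of nearby invariant metrics goes back to \cite{cfg}. What we need is the size of the error. The symbols $O(\omega)$, $O(\eta)$, $O(\ell)$ and $O(d)$ below denote bounds in every $C^k$ norm on unit space-time neighborhoods.

\begin{proposition}\label{weights}
There are smooth functions $b,u,f$ and a tensor $0\le\Theta\le g$ on $M$, defined for large $t$, with
$$|b-\log\V|+|u-\log\ell|+|f|\le C,$$
all of whose derivatives are bounded. Put
$$\omega=e^b/\ell,\qquad\eta=\ell/\omega .$$
Then $\omega\le1$, and the following holds.
\begin{enumerate}
\item Where $\omega$ is small there is a smooth unit line field $\pm\nu$. Locally, $(g,b,\nu)$ agrees up to $O(\omega)$ with the data of a family of metrics with two commuting Killing fields.
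\item Where $\eta$ is small, $u=\log\ell$ and $\Theta=\xi\otimes\xi$, where $\ell\xi=\exp_x^{-1}(\gamma x)$ for an element $\gamma$ realizing $\ell$. Locally, $(g,u,\xi,f)$ agrees up to $O(\ell)$ with the data of a family of metrics with one Killing field.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\gamma\ne1$ and that $d=d_\gamma(x,t_1)$ is small. Put $V_\gamma(y,t)=\exp_y^{-1}(\gamma y)$. We claim that on a space-time neighborhood of fixed size,
$$|V_\gamma|\ge cd,\qquad V_\gamma=O(d).$$
Take a sequence with $d\to0$ and $t_1\to\infty$. Then $\gamma$ converges to an element of $G$ which fixes $o$, and this is the identity. An isometry is controlled in every $C^k$ by its $1$-jet at a point. Hence $V_\gamma$, divided by the size of its $1$-jet at $x$, subconverges smoothly to a nonzero Killing field. The flow of this field is a limit of powers of $\gamma$, so it lies in $G$. Therefore the field has no zeros, and the claim follows.

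Let $Y_\gamma=V_\gamma(\cdot,t_1)/d$. By Taylor's formula, $V_\gamma(\cdot,t)=d\,Y_\gamma+O(d^2)$. Also $\gamma^*T-T=d\,L_{Y_\gamma}T+O(d^2)$ for every tensor $T$ with bounded derivatives. Thus $L_{Y_\gamma}g(t)=O(d)$.

Suppose that $\ell^2/\V$ is small at $(x,t_1)$. By Lemma \ref{types}, the elements of displacement at most $C\ell$ are powers of a single $\gamma$, which realizes $\ell$ on the whole neighborhood. In flow-box coordinates for $Y_\gamma$, the coefficients of $g(t)$ are constant along the flow lines up to $O(\ell)$. Freezing them along these lines gives the invariant family in (2).

Suppose that $\V/\ell$ is small, and take $\gamma_1,\gamma_2$ from Lemma \ref{types}. Any limits of $Y_{\gamma_1},Y_{\gamma_2}$ are independent, by the formula for $d_{\gamma_1^m\gamma_2^n}$. Since $G$ acts freely, the two fields are uniformly independent on the neighborhood. The field $Y_{\gamma_2}$ is $\gamma_1$-invariant, so their bracket is $O(\ell)$. Their flows therefore define coordinates in which the coefficients of $g(t)$ are independent of two variables, up to $O(\V/\ell)$. Again we freeze them.

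In this case take $\log|V_{\gamma_1}\wedge V_{\gamma_2}|$ as a local choice of $b$, and the normal to the two fields as a local choice of $\nu$. A short element $\gamma=\gamma_1^m\gamma_2^n$ has $V_\gamma=mV_{\gamma_1}+nV_{\gamma_2}+O(d_\gamma^2)$. Hence the choices made at nearby points differ by $O(\V/\ell)$.

On the remaining neighborhoods take $b$ equal to the constant $\log\V(x,t_1)$, respectively $u$ equal to $\log\ell(x,t_1)$ and $f=\Theta=0$. Patch the local choices with a partition of unity at unit scale which has bounded derivatives. Finally, subtract a constant from $b$ so that $\omega\le1$.
\end{proof}

We call $\omega$ the \emph{width}. On $M$ we define $a$ by the formula in (\ref{T1}), and $D,\sigma,\varphi$ as in Section 2. Where $\nu$ is defined we put $H=\langle\nabla b,\nu\rangle$.

The invariant families solve (\ref{flow}) up to the stated errors. Hence (\ref{T1}) and (\ref{T2}) hold up to $O(\omega)$. Likewise (\ref{S1}), (\ref{S3}) and (\ref{S4}) hold up to $O(\eta)$, and (\ref{S2}) holds up to $e^{-u}O(\eta)$. The relations which involve only globally defined quantities hold on all of $M$, because all their terms are bounded, after multiplying (\ref{S2}) by $e^u$.

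We will use the two measures
$$d\lambda=e^{-b}dV,\qquad dm=e^{-u}dV\approx\omega\,d\lambda .$$
Every unit ball has $\lambda$-measure $\approx1$, so $\lambda$ measures length along the necks. The measure $m$ is the area of the base.

\subsection{The necks}

When $A$ is diagonal in a fixed basis, the second estimate below reduces to the lower bound $\sigma\ge0$ for warped products \cite{list,lottsesum}.

\begin{proposition}\label{sharp}
Every limit of type 2 satisfies $a\le\frac12$ and
$$Q:=\langle A',n\rangle+\tfrac12\big(\langle A,n\rangle^2+a\big)\le\tfrac12$$
for all symmetric endomorphisms $n$ of the orbits with $|n|=1$. In particular,
$$|A'|\le\tfrac12(1-a),\qquad H^2\le1,\qquad|\sec|\le\tfrac12 .$$
\end{proposition}

\begin{proof}
Since $A'+A^2$ is bounded on a complete line, $A$ and $A'$ are bounded. After translating in space and time and passing to a limit, we may assume that the supremum in question is attained. At a maximum of $a$, (\ref{T2}) gives $0\le a-2a^2$.

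At a maximum of $Q$ over $(s,t,n)$, extend $n$ by parallel transport, first along $D$ and then along $\partial_s$. Put $\alpha=\langle A,n\rangle$ and $\beta=\langle A',n\rangle$. By (\ref{AA}),
$$0\le\mathcal LQ=(1-2a)Q-\beta^2-|A'+\alpha A|^2+\alpha^2a+\langle\mathcal R(A',A)A,n\rangle .$$
Maximality in $n$ gives $A'+\alpha A=(\beta+\alpha^2)n$, and comparison with $-n$ gives $\beta\ge0$. So the last term equals $(\beta+\alpha^2)\langle\mathcal R(n,A)A,n\rangle$, which is nonpositive. The other terms add up to
$$Q-2Q^2-\tfrac12(a-\alpha^2)^2 .$$
Hence $Q\le\frac12$.

The bound on $|A'|$ follows, and $H^2\le2a$. For a unit vector $e$ tangent to an orbit, $|Ae|^2\le\frac12(A(e,e)^2+a)$. Taking $n=\pm e\otimes e$ gives $|A'(e,e)|+|Ae|^2\le\frac12$. Together with $|\det A|\le\frac14$, this bounds the curvature.
\end{proof}

\begin{lemma}\label{area}
We have $\int_M\omega^{1/2}d\lambda\le C$ and $\lambda(M)\le Ct$. In particular $m(M)\le C$, $m\{\omega\le\delta\}\le C\delta^{1/2}$ and $\diam(M,g(t))\le Ct$.
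\end{lemma}

\begin{proof}
The function $\log\omega$ is uniformly Lipschitz. By (\ref{transport}),
$$\frac d{dt}\int\omega^{1/2}d\lambda=\int\big(\tfrac12D\log\omega-\kappa_b\big)\omega^{1/2}d\lambda .$$
Where $\ell$ is differentiable, it has the same differential as $d_\gamma$, for a minimizing $\gamma$. Take a sequence of such points with $\omega\to0$ and $t\to\infty$. By (\ref{T3}) and Proposition \ref{sharp}, the bracket subconverges to
$$\tfrac12\big(A'(e_2,e_2)-\tfrac12\big)+a-\tfrac12\le\tfrac34a-\tfrac12\le-\tfrac18 .$$
So for some $\delta>0$ and large $t$, the bracket is at most $-\frac1{16}$ on $\{\omega\le\delta\}$. On the complement it is bounded, and the complement has bounded $\lambda$-measure by Lemma \ref{types}. The first estimate follows.

Let $y=(a-\frac12)_+$. By (\ref{T2}), $\Box y\le-y-2y^2+C\omega$. By (\ref{T1}), $-\kappa_b\le y+C\omega$. Hence
$$\frac d{dt}\int y\,d\lambda\le-\int y\,d\lambda+C,\qquad\frac d{dt}\lambda(M)\le\int y\,d\lambda+C .$$
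This gives $\lambda(M)\le Ct$. A minimizing geodesic of length $L$ carries at least $L/2$ disjoint unit balls, which gives the diameter bound.
\end{proof}

Next we show that every point can be traced back in time to a point of definite width.

\begin{lemma}\label{chain}
There are $\delta_0>0$ and $t_0$ with the following property. For every $(x,t)$ with $t\ge t_0$ there is $(y,t')$ with $t'\le t$, such that either $\omega(y,t')\ge\delta_0$ or $t'\le t_0$, and
$$t-t'+|u(x,t)-u(y,t')|\le C|\log\omega(x,t)| .$$
\end{lemma}

\begin{proof}
We claim that if $\omega(x,t)<\delta_0$ and $t\ge t_0$, then $\omega\ge(1+c)\,\omega(x,t)$ somewhere in $B_t(x,1)\times[t-1,t]$. Iterating this at most $C|\log\omega(x,t)|$ times proves the lemma.

Suppose that the claim fails for all $\delta_0$, $t_0$ and $c$. We obtain a limit of type 2. Let $X$ be the Killing field coming from the shortest elements $\gamma$ at the base points. We have $\log\omega\ge b-\log d_\gamma$, with equality at the base point. So $v=b-\log|X|$ attains its maximum over $B(o,1)\times[-1,0]$ at $(o,0)$. There $Dv\ge0$ and $v_{ss}\le0$. By (\ref{T3}), $A'(e_2,e_2)\ge\frac12$, and Proposition \ref{sharp} forces $A=0$. But then $v_{ss}\ge\frac12$, a contradiction.
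\end{proof}

\subsection{The rate of collapse}

The proof of the next proposition uses the expander entropy of Feldman, Ilmanen and Ni \cite{fin}, with the correction for collapsing fibers found by Lott \cite{lott2010}. We apply it on $M$ itself rather than on a limit space.

\begin{proposition}\label{rate}
At every point, for large $t$, at least one of the following holds:
$$u\ge-C-C|\log\omega|\qquad\text{or}\qquad u\le-\tfrac t3+C+C|\log\omega| .$$
\end{proposition}

\begin{proof}
By Lemma \ref{types}, the space-time set $\{\omega\ge\delta_0\}$ splits into a part where $u\ge-C$, and a part $\Se$ where $u\to-\infty$ uniformly as $t\to\infty$. By Lemma \ref{chain}, it is enough to show that $u+t/3$ is bounded above on $\Se$.

Suppose it is not. Choose $(x_i,t_i)\in\Se$, with $t_i\to\infty$, at which $u+t/3$ is maximal on $\Se\cap\{t\le t_i\}$. Put $u_i=u(x_i,t_i)$ and fix $T>0$. The constants $C$ below depend on neither $i$ nor $T$.

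Let $r$ be a smoothing of $d_{t_i}(x_i,\cdot)$ with bounded gradient and Hessian. Let $w=e^{-\psi}$ solve the conjugate heat equation on $[t_i-T,t_i]$, with unit mass and with $w(t_i)$ proportional to $e^{-Kr}$. If $K$ is a large constant, volume comparison gives, at time $t_i$,
\begin{equation}\label{terminal}
\int e^rw\,dV\le C,\qquad we^u\le C,\qquad|\nabla\psi|\le C .
\end{equation}
Since $|\Box e^r|\le C(T)e^r$, we have $\int e^rw\,dV\le C(T)$ on the whole interval. Moreover $\eta\to0$ at bounded distance from $x_i$. So the errors in (\ref{S1}), which are bounded, have integrals against $w$ that tend to zero as $i\to\infty$.

First, $\frac d{dt}\int uw=\int(\Box u)w\le-\frac12+o(1)$. Hence, for large $i$,
\begin{equation}\label{lower}
\int uw\,dV\Big|_{t_i-T}\ge u_i+\tfrac T2-C .
\end{equation}

Next put $S=\ric+\nabla^2\psi$, $F=\int(R+|\nabla\psi|^2)w=\int(\tr S)w$ and $J=\int(\psi-u)w-F$. For the flow (\ref{flow}), Perelman's formulas \cite{perelman1} are $F'=F+2\int|S|^2w$ and $(\int\psi w)'=-F-\frac32$. Using $|S+\frac12(g-\Theta)|^2\ge0$, we get
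$$J'=\int\big(-2|S|^2-2\tr S-\tfrac32-\Box u\big)w\le\int\big(-2\langle S,\Theta\rangle+\tfrac12|g-\Theta|^2-\tfrac32-\Box u\big)w .$$
Since $\Theta\ge0$,
$$\int\langle\nabla^2\psi,\Theta\rangle w=\int\big(\Theta(\nabla\psi,\nabla\psi)-\dv\dv\Theta\big)w\ge-\int(\dv\dv\Theta)\,w .$$
So (\ref{S1}) gives $J'\le-\frac12\int f^2w+o(1)$. By (\ref{terminal}), $J(t_i)\ge-C$. Therefore $J(t_i-T)\ge-C$ for large $i$.

Put $\rho=we^u$. Since $F\ge\min R\ge-C$, we conclude that $\int\rho\log\rho\,dm\le C$ at time $t_i-T$. By Young's inequality and Lemma \ref{area}, at that time
\begin{equation}\label{logw}
\tfrac12\int|\log\omega|\,w\,dV\le\int\rho\log\rho\,dm+\int\omega^{-1/2}dm\le C .
\end{equation}

Fix $L$, and apply Lemma \ref{chain} at time $t_i-T$ to a point with $r\le L$. There $\omega\ge c(L,T)$ and $u\le u_i+C(L,T)\to-\infty$. So for large $i$ the point $(y,t')$ lies in $\Se$. By the choice of $(x_i,t_i)$,
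$$u\le u_i+\tfrac T3+C|\log\omega|\qquad\text{on }\{r\le L\}.$$
On the complement, $u\le u_i+C(T)(1+r)$. If $L$ is large, depending on $T$, the last term contributes at most $1$ to the integral against $w$. With (\ref{logw}) we obtain
$$\int uw\,dV\Big|_{t_i-T}\le u_i+\tfrac T3+C .$$
For large $T$ this contradicts (\ref{lower}).
\end{proof}

For $\delta>0$ and large $t$, the set $\{\omega\ge\delta\}$ is therefore the disjoint union of a set $\Hy_\delta(t)$, where $u\ge-C(\delta)$, and a set $\Se_\delta(t)$, where $u\le-t/3+C(\delta)$. Since $b-u-\log\omega$ is bounded, Proposition \ref{rate} and Lemma \ref{area} also give
\begin{gather}
m\{|u+t/4|\le K\}\le C(K)e^{-ct}\quad\text{for every }K,\label{layer}\\
\omega\le Ce^{cb}\quad\text{on }\{b\ge-t/4\}.\label{cusp}
\end{gather}

\subsection{The Seifert pieces}

In what follows, $\epsilon(t)$ denotes a nonnegative integrable function which tends to zero. It may change from line to line.

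\begin{proposition}\label{seifert}
For all $\delta>0$ and $k\ge0$ there is such a function $\epsilon(t)$ for which, on $\Se_\delta(t)$,
$$\ell+|\partial_tu+\tfrac12|+|\nabla^{k+1}u|+|\nabla^{k+1}\Theta|+\big|\nabla^k\big(\ric+\tfrac12(g-\Theta)\big)\big|\le\epsilon(t).$$
\end{proposition}

Let $\chi=\chi_0(u+t/4)$, where $\chi_0$ is a cutoff function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. The derivatives of $\chi$ are bounded. By (\ref{layer}), they are supported on a set of exponentially small $m$-measure.

\begin{definition}
A tensor $Z$, bounded together with all its derivatives, is \emph{negligible} if $\int\chi|Z|\,dm\le Ce^{-ct}$.
\end{definition}

The errors $O(\eta)$ are negligible, because $\int\chi\eta\,dm\le C\int\chi\ell\,d\lambda\le Cte^{-t/4}$. The average of a nonnegative function over a unit ball of $\tilde M$ is at most $C$ times its average over the image ball in $M$. So interpolation in $\tilde M$ gives
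$$|\nabla^kZ|^2(x)\le\frac{C_k}{m(B(x,1))}\int_{B(x,1)}|Z|\,dm .$$
Together with (\ref{layer}) and $m(M)\le C$, this shows that spatial derivatives of negligible tensors are negligible. It also shows that they decay exponentially, pointwise, on $\Se_\delta(t)$.

\begin{proof}[Proof of Proposition \ref{seifert}]
We estimate $f$, $\sigma$ and $u$ in turn.

\step{1}{The twist $f$ is negligible.}

By (\ref{S2}) and Kato's inequality,
$$\Box|\varphi|-\kappa_u|\varphi|\le2e^u\dv(e^{-u}|\varphi|\nabla u)+C/\omega .$$
On the support of the derivatives of $\chi$ we have $|\varphi|+|\nabla\varphi|\le Ce^{t/4}$. So (\ref{transport}) and (\ref{layer}) give
$$\frac d{dt}\int\chi|\varphi|\,dm\le C\lambda(M)+Ce^{t/4-ct} .$$
By Lemma \ref{area}, $\int\chi|\varphi|\,dm\le Ce^{t/4-ct}$ for some $c>0$. Since $|f|=e^u|\varphi|\le e^{-t/4}|\varphi|$ on the support of $\chi$, the step follows. From now on $\Box u=-\frac12$, (\ref{S3}) and (\ref{S4}) hold up to negligible terms.

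\step{2}{$\int\chi\sigma_-\,dm\le Ce^{-ct}$, and $\int\chi|\sigma|\,dm$ is integrable in time.}

Here $\sigma_-=\max(-\sigma,0)$. By (\ref{S3}), up to negligible errors, $\Box\sigma_-\le-\sigma_-^2-\sigma_-$ and $-\kappa_u\sigma_-=\sigma_-^2$. Hence
$$\frac d{dt}\int\chi\sigma_-\,dm\le-\int\chi\sigma_-\,dm+Ce^{-ct},$$
which gives the first assertion. The second follows from the first and from
$$\frac d{dt}\int\chi\,dm\le-\int\chi\sigma\,dm+Ce^{-ct}.$$

\step{3}{There is an integrable function $\zeta(t)$ such that, for $x_0\in\Se_\delta(t)$ and $B=B_t(x_0,2)$,}
\begin{equation}\label{osc}
\int_B\int_B|u(x,t)-u(y,t)|\,dm(x)\,dm(y)\le\zeta(t).
\end{equation}

We double the variables. A finite-dimensional analogue of this step appears in the theory of consensus systems \cite{ht}. Work on $M\times M$, with the product flow and the measure $\hat m=m\otimes m$. Put
$$W=u(x,t)-u(y,t),\qquad Z=\chi(x)\chi(y)W_+,\qquad I(t)=\int Z\,d\hat m,$$
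and let $\hat\kappa=\kappa_u(x)+\kappa_u(y)$. We have $|W|\le Ct$ and $|\nabla W|\le C$. Moreover, $\Box W$ is the difference of the values of the negligible function $\Box u+\frac12$ at $x$ and at $y$. By Kato's inequality, (\ref{layer}) and Step 2, there is a function $z\ge0$ such that
\begin{equation}\label{Z}
\Box Z\le z,\qquad\int(z+\hat\kappa_-Z)\,d\hat m\le Ce^{-ct}.
\end{equation}
Thus $I'\le Ce^{-ct}$. Since $I\ge0$, it has finite total variation.

Let $\rho e^{-u(x)-u(y)}$ solve the conjugate heat equation of the product on $[t,t+1]$, where $\rho(t+1)$ is the characteristic function of
$$(B\times B)\cap\{W(\cdot,\cdot,t+1)\le0\}.$$
The equation for $\rho$ has bounded coefficients, so $0\le\rho\le C_0$. Lift it to $\tilde M\times\tilde M$, which has bounded geometry. Since $W$ is antisymmetric, $\rho(t+1)=1$ on at least half of $\tilde B\times\tilde B$, where $\tilde B=B_t(\tilde x_0,2)$. The lower bound for the fundamental solution then gives $\rho(t)\ge c$ on $B\times B$.

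By (\ref{Z}),
$$\frac d{dt}\int(C_0-\rho)Z\,d\hat m=\int(C_0-\rho)\Box Z\,d\hat m-C_0\int\hat\kappa Z\,d\hat m\le Ce^{-ct}.$$
We integrate over $[t,t+1]$ and use that $\rho Z=0$ at time $t+1$. Since $\chi=1$ on $B$, this gives
$$c\int_{B\times B}W_+(t)\,d\hat m\le C_0\big(I(t)-I(t+1)\big)+Ce^{-ct}.$$
The right side is integrable in $t$, which proves (\ref{osc}).

\step{4}{Pointwise estimates.}

Let $x_0\in\Se_\delta(t)$, and work on a small parabolic neighborhood of $(\tilde x_0,t)$, of fixed size. There the width is at least $c\delta$. So integrals against $m$ over nearby unit balls control averages in $\tilde M$, with a constant $C(\delta)$.

The function $W$ solves the heat equation up to an error which is exponentially small in every $C^k$, and $\nabla_xW=\nabla u$. By (\ref{osc}) and interior estimates,
$$|\nabla^{k+1}u|(x_0,t)\le C(\delta,k)\Big(\int_{t-1}^t\zeta+e^{-ct}\Big)\le\epsilon(t).$$
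Regard the second relation in (\ref{S3}) as a linear equation for $\sigma$, with the bounded smooth coefficient $\sigma-1$. We have just estimated its inhomogeneous terms. So Step 2 and interior estimates give $|\nabla^k\sigma|\le\epsilon(t)$. The proposition now follows from (\ref{S1}), (\ref{S3}) and (\ref{S4}).
\end{proof}

\subsection{The hyperbolic pieces}

Put $E=\ric+\frac12g$, so that $\partial_tg=-2E$. We first show that the hyperbolic region advances into the necks at a definite speed.

\begin{lemma}\label{depth}
$\sup\{|E|(x,t):b(x,t)\ge-t/10\}\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$. Choose $L$ large, and then $t_1\ge8L$ large. Put
$$p(t)=-L-\tfrac18(t-t_1),\qquad\mathcal D=\{(x,t):t\ge t_1,\ p(t)\le b\le-L\}.$$
By (\ref{cusp}), $\omega\le Ce^{cb}$ is small on $\mathcal D$. By Proposition \ref{sharp} and compactness, on $\mathcal D$ we have $a\le0.51$, $H^2\le1.01$ and $Db\le-\frac14$. For the last inequality, note that $\tr A'-1\le\frac1{\sqrt2}-1$ in limits of type 2.

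On $\{b=-L\}$ only limits of type 0 occur, so this set lies far out in almost exact hyperbolic cusps. There we orient $\nu$ so that $H>0$. Then $H$ and $a$ are as close to $1$ and $\frac12$ as we wish. Since $Db\le-\frac14$, the backward flow lines of $D$ stay in $\mathcal D$ until they meet $\{b=-L\}$, transversally. So $\mathcal D$ deformation retracts onto that set, and the orientation of $\nu$ extends to $\mathcal D$.

We compare
$$Y=1-H+2(a-\tfrac12)_+\qquad\text{with}\qquad\Psi=2\varepsilon+C_1(e^{-cL}-e^{cb})+\Psi_0,\quad\Psi_0=4e^{-(b-p)/2}.$$
The function $Y$ is the maximum of two smooth functions. By (\ref{T2}), the one which is active at a given point satisfies $\Box Y\le C\omega$ there, if $a\ge\frac12$ or $H\ge0$. In the remaining case $Y=1+|H|\ge1$, and $H^2\le2a+C\omega$ gives
$$\Box Y\le\tfrac12|H|(1-H^2)+C\omega\le\tfrac18Y+C\omega .$$
On the other hand, (\ref{T1}) gives
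$$\Box(-e^{cb})\ge\tfrac c2e^{cb},\qquad\Box\Psi_0=\big(\tfrac7{16}-\tfrac14H^2+O(\omega)\big)\Psi_0\ge\tfrac16\Psi_0 .$$
Fix $C_1$, independently of $L$, so that $\Box\Psi>\frac16\Psi_0+C\omega$. We take $L$ so large that $C_1e^{-cL}\le\varepsilon$.

On both boundary parts of $\mathcal D$ we have $Y<\Psi$. At a first interior point where $Y=\Psi$, we would have $\Box Y\ge\Box\Psi$. This is impossible, because $Y=\Psi\ge1$ implies $\frac16\Psi_0\ge\frac16(Y-3\varepsilon)>\frac18Y$. Hence $1-H\le3\varepsilon+\Psi_0$ on $\mathcal D$.

Now take points with $b(x_i,t_i)\ge-t_i/10$ and $t_i\to\infty$. A limit of type 0 is hyperbolic. Type 1 is excluded by Proposition \ref{rate}. In type 2 we have $b\to-\infty$ and $\Psi_0\to0$ near the base points. As $\varepsilon$ is arbitrary, $|H|\ge1$ on the limit. Since $a\le\frac12$, it follows that $A=\pm\frac12\mathrm{Id}$, and the limit is again hyperbolic.
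\end{proof}

\begin{proposition}\label{hyperbolic}
For all $\delta>0$ and $k\ge0$ there are $C,c$ such that $|\nabla^kE|\le Ce^{-ct}$ on $\Hy_\delta(t)$.
\end{proposition}

\begin{proof}
In dimension three, $\rem$ differs from the tensor of constant curvature $-\frac14$ by at most $C|E|$. So the evolution of the Ricci tensor gives
$$\partial_tE=\Delta E+\tfrac12\big(E-(\tr E)g\big)+E*E .$$
As in \cite{koiso}, expanding $\int|\nabla_iE_{jk}-\nabla_jE_{ik}|^2\ge0$ and integrating by parts gives
$$\int|\nabla E|^2dV\ge\int\big(\tfrac34|E|^2-\tfrac14(\tr E)^2-C|E|^3\big)dV .$$
Therefore
$$\frac d{dt}\int|E|^2dV\le-\tfrac12\int|E|^2dV+C\int|E|^3dV .$$
On $\{b\ge-t/10\}$ the cubic term can be absorbed, by Lemma \ref{depth}. The complement has volume at most $e^{-t/10}\lambda(M)\le Cte^{-t/10}$. So $\int|E|^2dV$ decays exponentially. On $\Hy_\delta(t)$ we have $\V\ge c(\delta)$, and interpolation finishes the proof.
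\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{bounds}]
The diameter bound is in Lemma \ref{area}. Limits of type 0 have curvature $-\frac14$. By Proposition \ref{seifert}, a limit of type 1 is locally the product of a line with a surface of curvature $-\frac12$. Limits of type 2 are covered by Proposition \ref{sharp}. Both estimates descend from the finite cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Theta_*=\Theta$ on $\Se_\delta(t)$, and $\Theta_*=0$ on $\Hy_\delta(t)$. By Propositions \ref{seifert} and \ref{hyperbolic}, on $\{\omega\ge\delta\}$ we have
\begin{equation}\label{final}
|\partial_tg+\Theta_*|+|\nabla^{k+1}\ric|\le\epsilon(t),
\end{equation}
where $\epsilon$ depends on $\delta$ and $k$. Let $\mu_t$ denote $dm$ on $\Se_\delta(t)$, and $dV$ on $\Hy_\delta(t)$. In both cases $|\partial_t\log\mu_t|\le\epsilon(t)$. Define
$$\Omega=\{x\in M:\liminf_{t\to\infty}\omega(x,t)>0\}.$$

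\step{1}{If $\omega(x,t_1)\ge\delta$ and $t_1$ is large, depending only on $\delta$, then $x\in\Omega$.}

Let $B=B_{t_1}(x,1)$. Then $\mu_{t_1}(B)\ge c_1(\delta)$, while $\mu_t(B_t(x,2))\le C_2\,\omega(x,t)$ at all times. As long as
$$\omega(x,t)\ge c_1/(4C_2)\qquad\text{and}\qquad B\subset B_t(x,2),$$
the estimates above apply on $B$. By continuity of $u$, the point $x$ stays of the same kind. If $t_1$ is large, we get $g(t)\le2g(t_1)$ on $B$, and $\mu_t(B)\ge c_1/2$. This improves both conditions, so they hold for all $t\ge t_1$. In particular,
\begin{equation}\label{mass}
\mu_t(B_t(x,2))\ge c_1(\delta)/2\qquad\text{for all }t\ge t_1 .
\end{equation}
It follows that $\Omega$ is open. It is nonempty, since Theorem \ref{bamler} provides at least one block.

\step{2}{Convergence of distances.}

Fix $x\in\Omega$ and $r>0$. For large $t$, the width is bounded below on $B_t(x,3r+6)$. We claim that for $y,z\in B_t(x,r+2)$ and almost every large $t$,
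\begin{equation}\label{dist}
|\partial_td_t(y,z)|\le C(r)\,\epsilon(t).
\end{equation}
By (\ref{final}), it is enough to show in the Seifert case that $\int\Theta(\alpha',\alpha')\le C(r)\ell$ along a unit speed minimizing geodesic $\alpha$ of $M$ from $y$ to $z$.

Let $d$ be the length of $\alpha$, and let $d'=\min(d/2,c)$, with $c$ smaller than the injectivity radius of $\tilde M$. For a point $P$ on a lift of $\alpha$, choose $P'$ on the same lift at distance $d'$. Since $\alpha$ minimizes in $M$, we have $d_t(P',\gamma^{\pm1}P)\ge d'$ for the shortest element $\gamma$. Expanding $d_t^2(P',\cdot)$ at $P$ gives $|\langle\alpha',\xi\rangle|\le C\ell/d'$. This proves (\ref{dist}).

We apply (\ref{dist}) forward and backward in time. There is $t(r)$ such that a point which lies in $B_t(x,r)$ for one $t\ge t(r)$ lies in $B_t(x,r+1)$ for all $t\ge t(r)$. Hence
$$\Omega_x=\{y:\ \sup\nolimits_td_t(x,y)<\infty\}$$
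is open and connected, and it is contained in $\Omega$. These sets partition $\Omega$, so they are its components.

On $\Omega_x$ the distances $d_t$ converge to a continuous pseudometric $d_\infty$. The sets $K_r=\{d_\infty(x,\cdot)\le r\}$ are compact, and the convergence is uniform on them. For large $t$,
\begin{equation}\label{balls}
B_t(x,r-o(1))\subset K_r\subset B_t(x,r+o(1)).
\end{equation}
Thus $(M,g(t),x)$ converges, as $t\to\infty$, to the metric quotient $O=\Omega_x/\{d_\infty=0\}$. The quotient map $\pi:\Omega_x\to O$ is proper.

For every sequence of times, $O$ is isometric to the space $N/G$ of Lemma \ref{types}. So it is either a hyperbolic piece or, by Proposition \ref{seifert}, a complete surface of curvature $-\frac12$. Since $\vol(M)\le Cm(M)\le C$, the volumes and areas of all these limits have a finite sum. Each of them is bounded below by a positive constant. Hence $\Omega$ has finitely many components.

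\step{3}{Smooth convergence.}

On a compact set $K\subset\Omega$ we have $\partial_tg\le-\Theta_*+\epsilon(t)g$. So $g(t)$ converges pointwise to a tensor $g_\infty\ge0$, and $\int^\infty\Theta_*\,dt$ is finite at each point.

Fix a large $t_1$, and let $\iota:(K,g(t_1))\to(M,g(t))$ be the inclusion. Put $Z_k=\nabla^kd\iota$, where the connection of $g(t_1)$ is used on the domain and that of $g(t)$ on the target. The time derivative of the latter connection is linear in $\nabla\ric$. So $\partial_tZ_k$ is a sum of terms
$$\nabla^j\ric*Z_{i_0}*\dots*Z_{i_j},\qquad j\ge1,\quad i_0,\dots,i_j<k .$$
The norm on the target grows at rate at most $\epsilon(t)$. By (\ref{final}) and induction on $k$, each $|Z_k|$ is bounded for all time. Since $g(t)=\langle d\iota,d\iota\rangle$, all derivatives of $g(t)$ with respect to $g(t_1)$ are bounded on $K$. Hence $g(t)\to g_\infty$ smoothly.

In the hyperbolic case $|\partial_tg|$ decays exponentially. So $g_\infty$ is a metric of curvature $-\frac14$, and the convergence is exponential. Its distance function is $d_\infty$, so $(\Omega_x,g_\infty)=O$.

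\step{4}{In the Seifert case, $\pi$ is a circle bundle and $g_\infty=\pi^*g_O$.}

Fix $y\in\Omega_x$, and choose $t_i\to\infty$ with $\Theta(y,t_i)\to0$. Near $y$, compose a lift of $\iota$ with the maps which realize the convergence to $N$, and then with the projection $N\to N/G=O$. By Step 3, the resulting maps have bounded derivatives of all orders, and a subsequence converges to $\pi$. So $\pi$ is smooth, and at $y$,
$$\pi^*g_O=\lim(g-\Theta)(t_i)=g_\infty,\qquad\pi^*dA_O=\pm\lim\vartheta(t_i),$$
where $\vartheta$ is the two-form $dV(\xi,\cdot,\cdot)$.

By Proposition \ref{seifert}, $\partial_t\xi=\frac12\xi$ and $\partial_tdV=-\frac12dV$, up to errors $\epsilon(t)$. Hence $|\partial_t\vartheta|_{g(t)}\le\epsilon(t)$. Since $g(t)\le2g(t_1)$, also $|\partial_t\vartheta|_{g(t_1)}\le2\epsilon(t)$. At time $t_1$ the form $\vartheta$ has unit length. If $t_1$ is large, its limit is therefore not zero.

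So $\pi$ is a proper submersion, and hence a fiber bundle. Two points of one fiber are joined by $g(t)$-geodesics whose images under $\pi$ shrink to a point. By local triviality, the fibers are connected, so they are circles.

\step{5}{There are no other limits.}

Let $(y_i,t_i)$ be as in part (3) of the theorem. Suppose that $\omega(y_i,t_i)\ge\delta$ along a subsequence. By Step 1, we may assume that all $y_i$ lie in one component $\Omega_j$. By (\ref{mass}), the balls of radius $3$ about $\pi(y_i)$ have measure bounded below. Since $O_j$ has finite measure, the points $y_i$ lie in a fixed $K_r$. By (\ref{balls}), this contradicts $d_{t_i}(y_i,x_j)\to\infty$. So the limit is of type 2, and $N/G$ is a line.

Finally we return to the original manifold. The finite group of deck transformations preserves $\V/\ell$, and hence $\Omega$, $g_\infty$ and $d_\infty$. It permutes the components and their fibrations. Passing to the quotient turns the circle bundles into Seifert fibrations over hyperbolic orbifolds, and the lines into lines or half-lines. This proves Theorem \ref{main}.
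\end{proof}

\begin{remark}
In the cover used above, Proposition \ref{seifert} also shows that $e^{t/2}\ell$ converges to a positive constant on each Seifert component of $\Omega$. Thus, in the unrescaled flow $\bar g$, the collapsing circles have a finite nonzero limiting length.
\end{remark}

\end{document}
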